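\documentclass[a4paper,12pt]{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand\Z{{\mathbb Z}}
\newcommand\F{{\mathbb F}}
\newcommand\I{{\mathcal I}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}[theorem]{Problem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Hadamard matrices of order $2^tn$ with bounded $t$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Leung and Momihara constructed Hadamard matrices of orders $4(uv+1)$ and $8(uv+1)$ for special values of $u$ and $v$. We remove every restriction on $u$ and $v$ at the cost of a constant factor: there is an absolute constant $t$ such that a Hadamard matrix of order $2^tn$ exists for every positive integer $n$. In particular, the orders of Hadamard matrices have bounded gaps and positive lower density. We also extend their family of order $4(3q^2+1)$ to all prime powers $q\equiv 3\pmod 8$.
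\end{abstract}

\maketitle

\section{Introduction}

We start with notation. The identity matrix and the all-one matrix are written $I$ and $J$, with the order as a subscript if necessary. A {\it weighing matrix} is a square $(0,\pm1)$-matrix $P$ such that $PP^{\mathrm T}$ is scalar. Permutations are identified with permutation matrices. A finite subset of an abelian group $G$ is identified with its sum in $\Z[G]$. For a matrix $A$ over $\Z[G]$, we obtain $A^\ast$ by transposing $A$ and inverting the group elements. If $G$ is finite, we view elements of $\Z[G]$ as matrices through the regular representation. The word {\it bounded} and the symbol $O(\cdot)$ refer to absolute constants.

Four subsets $B_0,\ldots,B_3$ of a finite abelian group $G$ form a {\it difference family of type $H_4^\ast$} if $\sum_i|\psi(B_i)|^2=|G|+1$ for every nontrivial character $\psi$. The Wallis--Whiteman array turns such a family into a Hadamard matrix of order $4(|G|+1)$ \cite[Theorem~4.17]{WSW}. Using these families and an analogue with eight blocks, Leung and Momihara proved the following.

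\begin{theorem}[\cite{LM}]\label{thm:LM}
Let $\Phi_1=\{q^2: q\equiv1\pmod 4\mbox{ a prime power}\}$, $\Phi_2=\{m^4,9m^4: m\mbox{ odd}\}$ and $\Phi=\Phi_1\cup\Phi_2\cup\{5\}$. Hadamard matrices of the following orders exist:
\begin{itemize}
\item[(1)] $4(2v+1)$ for $v\in\Phi\cup\{13,37\}$;
\item[(2)] $4(3v+1)$ and $4(5v+1)$ for $v\in\Phi$;
\item[(3)] $8(uv+1)$ for $u\in\Phi_1\cup\Phi_2$ and $v\in\Phi$.
\end{itemize}
\end{theorem}

Leung, Momihara and Xiang \cite{LMX} later extended (1) to $v=q^2$ for prime powers $q=12c^2+4c+3$.

For unrestricted $n=uv+1$, the known constructions give order $2^tn$ with an exponent $t$ that grows with $n$. Seberry \cite{S76} obtained $t=O(\log n)$, and Craigen \cite{C95} improved the constant. Recently $t=O(\sqrt{\log n})$ was proved in \cite[Appendix~D]{Tr}. That appendix also quotes a theorem of Young, by which the gaps between Hadamard orders near $x$ are $O(8^{\log^\ast x})$, where $\log^\ast$ is the iterated logarithm. This is the strongest general result of which we are aware. It does not decide whether the Hadamard orders have positive density, a question studied in \cite{dLG}. (For recent progress on partial Hadamard matrices, see \cite{Y}.) One is thus led to the following problem.

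\begin{problem}
Does Theorem~\ref{thm:LM} hold for all $u$ and $v$ if the factors $4$ and $8$ are replaced by a fixed power of two?
\end{problem}

Our main theorem answers this in the affirmative.

\begin{theorem}\label{thm:main}
There is an absolute constant $t$ such that a Hadamard matrix of order $2^tn$ exists for every positive integer $n$.
\end{theorem}

The Hadamard conjecture asserts that one can take $t=2$. We do not prove this. Our constant is very large and we have not computed it, so Theorem~\ref{thm:main} does not contain Theorem~\ref{thm:LM}. With the original factor $4$, we enlarge the range of Theorem~\ref{thm:LM}~(2) as follows.

\begin{theorem}\label{thm:three}
For every prime power $q\equiv3\pmod 8$, there is a Hadamard matrix of order $4(3q^2+1)$.
\end{theorem}

Apart from \cite{S76}, the proof of Theorem~\ref{thm:main} uses two known results. The first comes from the Menon difference sets that also lie behind $\Phi_2$. The second is the case of fourth powers in Waring's problem with friable numbers.

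\begin{theorem}[\cite{Ch,T84}]\label{thm:menon}
For every odd $m$, there is a Hadamard matrix of order $4m^4$.
\end{theorem}

\begin{theorem}[\cite{DS}]\label{thm:waring}
There are constants $s$ and $C$ such that every sufficiently large integer $a$ is a sum of $s$ fourth powers of positive integers having no prime factor greater than $(\log a)^C$.
\end{theorem}

Our construction is modelled on that of Miyamoto \cite{M91}, who combined a conference matrix of order $n+1$ with a Hadamard matrix of order $n-1$. We use the orders $n+\gamma$ and $n-\gamma$, divisible by large powers of $5$ and $13$ respectively, and we replace the zero diagonal by a band of width $\gamma$. Section~\ref{sec:sign} collects general composition rules, and Section~\ref{sec:sets} provides the subsets to which they are applied. In Section~\ref{sec:band} we construct the matrix of order $n+\gamma$ with the required band. Section~\ref{sec:DF} proves Theorem~\ref{thm:three}, and the last section completes the proof of Theorem~\ref{thm:main}.

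\section{Signable patterns and signable subsets}\label{sec:sign}

A {\it pattern} on a finite set $\Omega$ is a $(0,1)$-matrix indexed by $\Omega$ with constant row sum. This row sum is its {\it degree}.

\begin{definition}
\begin{itemize}
\item[(i)] A pattern $S$ is {\em $k$-signable} if the entries of $S\otimes J_k$ can be given signs so as to form a weighing matrix.
\item[(ii)] A finite subset $D$ of an abelian group $G$ is {\em $k$-signable} if there is a $k\times k$ matrix $A$ over $\Z[G]$ with $AA^\ast=k|D|I$, all of whose entries have the form $\sum_{g\in D}\pm g$.
\end{itemize}
We say {\em signable} to mean $k$-signable for a bounded power of two $k$.
\end{definition}

By taking a Kronecker product, $k$-signable implies $km$-signable for every Hadamard order $m$. Thus we may always use a common $k$ for several signable objects. If $S\otimes J_2$ or $S\otimes J_4$ is signable, then so is $S$. Our aim is to show that $J_n$ is signable.

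The first rule is a form of Kharaghani's rank one blocks \cite{K85} and of Craigen's weaving \cite{Cw}.

\begin{lemma}\label{lem:weave}
Let $S=\sum_iS_i$ be a pattern on $\Omega$, where $S_i$ is a $k$-signable pattern on $\Omega_i\subseteq\Omega$, extended by zeros. Suppose that the $S_i$ have the same degree, and that each point lies in exactly $m$ of the sets $\Omega_i$, where $m$ is a power of two. Then $S$ is $km$-signable.
\end{lemma}
\begin{proof}
The direct sum $P$ of the given weighing matrices is a weighing matrix. Number the $m$ sets through each point, so that $P$ is indexed by $\Omega\times\Z_k\times\Z_m$. An $m\times m$ block of $P$ has exactly one nonzero entry if the corresponding entry of $S\otimes J_k$ is $1$, and it is zero otherwise. If $H$ is a Hadamard matrix of order $m$, then $(I\otimes H)P(I\otimes H)$ is as required.
\end{proof}

For a fixed $z\in G$, put $D^\dagger=zD^\ast$. We call $D$ {\it symmetric} (with respect to $z$) if $D^\dagger=D$.

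\begin{lemma}\label{lem:sum}
Let $k$ be a Hadamard order, and let $D,E$ be disjoint finite subsets of $G$.
\begin{itemize}
\item[(1)] If $D$ and $E$ are $k$-signable and $D\cup E$ is symmetric, then $D\cup E$ is $2k^2$-signable.
\item[(2)] Let $G$ be finite. If $D$ is $kw$-signable, $E$ is $k$-signable and both are symmetric, then the pattern $D\otimes J_w+E\otimes I_w$ is $2k^2$-signable.
\item[(3)] A disjoint union of at most $r$ pairs $B,B^\dagger$, with each $B$ being $k$-signable, is $k_r$-signable, where $k_r=\frac12(2k)^{2^r}$.
\end{itemize}
\end{lemma}
\begin{proof}
We prove (1) and (2) together, taking $w=1$ in (1). Let $R$ be the ring of $w\times w$ matrices over $\Z[G]$. Regard the matrix $A$ given for $D$ as a $k\times k$ matrix over $R$, and the matrix $A'$ given for $E$ as a $k\times k$ matrix over the center of $R$. Put
\[
P=A\otimes I_k+I_k\otimes A',\qquad Q=A\otimes I_k-I_k\otimes A'.
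\]
Then $PQ=QP$, and $PP^\ast+QQ^\ast=P^\ast P+Q^\ast Q$ is scalar. Let $K$ be the matrix indexed by $\Z_k^2$ which is a Hadamard matrix on each line $\{(i,j):i+j=c\}$ and is zero between different lines. Then
\[
M=\begin{pmatrix}PK&QK\\ zQ^\ast K&-zP^\ast K\end{pmatrix}
\]
has $MM^\ast$ scalar. A line parallel to either axis of $\Z_k^2$ meets each line $i+j=c$ once. Hence each entry of $PK$ and $QK$ has the form $\pm a\pm a'$, where $a$ and $a'$ are entries of $A$ and $A'$. Each entry in the lower half of $M$ likewise has the form $z(\pm a\pm a')^\ast$. By the symmetry assumptions, all entries have the required support.

For (3), note that $k_0=k$ and $k_{i+1}=2k_i^2$. If $B$ is $k$-signable, so is $B^\dagger$, and (1) shows that $B\cup B^\dagger$ is $k_1$-signable. Now add the pairs one at a time, using (1).
\end{proof}

An {\it $(a,b)$-box} is a set $\{gx^iy^j:0\le i<a,\ 0\le j<b\}$ of $ab$ distinct elements of an abelian group. We say that $(a,b)$ is $k$-signable if this set is $k$-signable when $g=1$ and $x,y$ are indeterminates. By substitution, every $(a,b)$-box is then $k$-signable, and so is $(1,ab)$. The next rule is the usual product of complementary sets of sequences, cf.~\cite{TL}.

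\begin{lemma}\label{lem:prod}
If $(a,b)$ and $(a',b')$ are $k$-signable, so is $(aa',kbb')$.
\end{lemma}
\begin{proof}
Take $A(x,y)\,\mathrm{diag}(1,y^b,\ldots,y^{(k-1)b})\,A'(x^a,y^{kb})$.
\end{proof}

\section{Two families of signable subsets}\label{sec:sets}

We first treat boxes of arbitrary size. Here we allow $k$ to grow, but only through its odd part.

\begin{definition}
An {\em $(a,M)$-sequence} is a polynomial $A(x)=\sum_{j=0}^{a-1}A_jx^j$ with $AA^\ast=aI$, where each $A_j$ is an $M\times M$ $(0,\pm1)$-matrix with exactly one nonzero entry in every row.
\end{definition}

The following properties are immediate.
\begin{itemize}
\item[(s1)] The identity matrix is a $(1,M)$-sequence. If $H$ is a Hadamard matrix of order $a$, then $H\,\mathrm{diag}(1,x,\ldots,x^{a-1})$ is an $(a,a)$-sequence.
\item[(s2)] The direct sum of an $(a,M)$-sequence and an $(a,M')$-sequence is an $(a,M+M')$-sequence.
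\item[(s3)] If $A$ is an $(a,M)$-sequence and $B$ is a $(b,M)$-sequence, then $A(x)B(x^a)$ is an $(ab,M)$-sequence.
\item[(s4)] If moreover $H$ is a Hadamard matrix of order $M$, then $A(x)B(y)H$ shows that $(a,b)$ is $M$-signable.
\end{itemize}

\begin{lemma}\label{lem:allwidth}
Let $m$ be odd. A $(4m^4,M)$-sequence exists for every multiple $M$ of $4$ with $M\ge16m^{20}$.
\end{lemma}
\begin{proof}
Put $a=m^4$. We first treat one power of two $M$, in the spirit of \cite{C95}. By (s1) and (s3), there is a $(2^j,2)$-sequence for every $j\ge0$. Take the two entries in the first row of such a sequence for each term $2^j$ in the binary expansion of $a$, and translate them. This gives $(0,\pm1)$-polynomials $f_1,\ldots,f_r$, with $r\le2\log_2(2a)$, whose supports partition $\{0,\ldots,a-1\}$ and which satisfy $\sum_if_if_i^\ast=a$.

Write $X^\dagger=x^{2a-1}X^\ast$, and put $g_{2i-1}=f_i+f_i^\dagger$ and $g_{2i}=f_i-f_i^\dagger$. Starting from $X_0=(0)$, define
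\[
X_l=\begin{pmatrix}X_{l-1}&g_lI\\-g_l^\dagger I&X_{l-1}^\dagger\end{pmatrix},\qquad 1\le l\le2r.
\]
By induction $X_lX_l^\ast=X_l^\ast X_l=\sum_{j\le l}g_jg_j^\ast I$, which equals $4aI$ for $l=2r$. Index $X_{2r}$ by $\{0,1\}^{2r}$. An entry is $\pm g_l$ if its two indices differ only in coordinate $l$, and it is zero otherwise.

Multiply column $u$ by $x^{2a}$ whenever $u_1+u_3+\cdots+u_{2r-1}$ is odd. In each row, exactly one of $g_{2i-1}$ and $g_{2i}$ is multiplied. These two polynomials have the same support, and these supports partition $\{0,\ldots,2a-1\}$ as $i$ varies. So we obtain a $(4a,4^r)$-sequence, where $4^r\le16a^4$.

On the other hand, Theorem~\ref{thm:menon} and (s1) give a $(4a,4a)$-sequence. Since $a$ and $4^{r-1}$ are coprime and $M/4\ge4^{r-1}a$, the number $M$ is a nonnegative integer combination of $4a$ and $4^r$. Now apply (s2).
\end{proof}

\begin{proposition}\label{prop:wide}
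For each $r$ there are a constant $C_r$ and a power of two $k$ with the following property. Let $n$ be sufficiently large, let $p\in\{5,13\}$, and let $e\ge C_r(\log n)^{1/3}$ be a power of two. Then every disjoint union of at most $r$ pairs $B,B^\dagger$ of boxes with sides at most $n$ is $kp^e$-signable.
\end{proposition}
\begin{proof}
Put $\eta=\exp((\log n)^{1/3})$. Let $\mathcal L$ be the set of $a$ such that an $(a,M)$-sequence exists for every multiple $M\ge16\eta^{20}$ of $4$. This set is closed under multiplication. It contains $1$ and $2$, and by Lemma~\ref{lem:allwidth} it contains $4m^4$ for all odd $m\le\eta$.

{\it Claim.} Every positive integer $a\le n$ is a sum of boundedly many elements of $\mathcal L$.

Let $b=1+\lfloor\log a/(2\log\eta)\rfloor$, and write $a=4^ba_1+a_0$ with $0\le a_0<4^b$. By Theorem~\ref{thm:waring}, $a_1$ is a sum of boundedly many numbers $m^4$, where $m$ has no prime factor greater than $\eta$. (If $a_1$ is small, use $m=1$.) Write the odd part of $m$ as a product of as few factors $\le\eta$ as possible. At most one of them is $\le\sqrt\eta$, so there are at most $b$ of them. Hence $4^bm^4\in\mathcal L$. If $a_0>0$, then $\log a_0\le2+\log a/\log\eta$. After three such steps the remainder is bounded, and it is a sum of boundedly many $1$'s. This proves the claim.

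By the claim, the given set is a disjoint union of at most $R$ pairs $B,B^\dagger$ of boxes with both sides in $\mathcal L$, where $R$ depends only on $r$. Put $f=e/2^R$ and $M=4p^f$. If $C_r$ is large enough, then $4\mid f$ and $M\ge16\eta^{20}$. By Theorem~\ref{thm:menon}, $M$ is a Hadamard order, so each of these boxes is $M$-signable by (s4). Lemma~\ref{lem:sum}~(3) now gives the result with $k=\frac12\cdot8^{2^R}$.
\end{proof}

We next find, in any residue class modulo a power of $65$, a length for which $k$ is bounded. Products that adjust one digit at a time are used in the same way, in base $2$, in \cite[Appendix~D]{Tr}.

\begin{proposition}\label{prop:narrow}
Let $e$ be a power of two, let $W=5^{2e}$, and let $\rho\in\Z$. There is a positive integer $\delta\equiv\rho\pmod{65^{4e}}$ with $\log\delta=O(e^2)$ such that $(1,\delta)$, $(W-1,\delta)$ and $(W,\delta)$ are signable.
\end{proposition}
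\begin{proof}
For a power of two $k\ge2$, let $b_k(a)$ be the least $b\ge0$ such that $(a,2^{b'})$ is $k$-signable for all $b'\ge b$, or $\infty$ if there is none. This is nonincreasing in $k$. Lemma~\ref{lem:prod} with $k=2$ gives $b_k(1)=0$. A box is symmetric for a suitable $z$, so Lemmas~\ref{lem:prod} and~\ref{lem:sum}~(1) give
\[
b_k(aa')\le b_k(a)+b_k(a')+\log_2k,\qquad b_{2k^2}(a+a')\le\max\{b_k(a),b_k(a')\}.
\]
Only additions increase $k$. Thus, for a bounded $k$, we have $b_k(a)=0$ for $a\le65$, and then $b_k(5^j),b_k(65^j)=O(j)$. After one more increase of $k$, the same bound holds for $5^j+1$ and $65^j+1$. Consider the numbers
\[
W,\qquad W-1=4\prod_{j=1,2,4,\ldots,e}(5^j+1),\qquad P=c_0+\prod_{j=1}^{4e-1}(1+65^j)^{c_j}\quad(0\le c_j<65).
\]
After a last increase of $k$, all of them satisfy $b_k\le B$ for one integer $B=O(e^2)$. Then $(1,2^BP)$ is $k$-signable. By Lemma~\ref{lem:prod}, so is $(a,\delta)$ for $\delta=k4^BP$ and $a\in\{1,W-1,W\}$.

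Multiplying a number $\equiv1\pmod{65}$ by $1+65^j$ increases its $j$th digit in base $65$ by one (modulo $65$) and leaves the lower digits unchanged. So $P$ takes every value modulo $65^{4e}$. Since $k4^B$ is prime to $65$, we can arrange that $\delta\equiv\rho$. Finally, $\log P=O(e^2)$.
\end{proof}

\section{Constructing signable patterns with a band removed}\label{sec:band}

In this section $n$ is a sufficiently large multiple of $16$. We will apply Proposition~\ref{prop:wide} only with a bounded $r$. Let $e$ be the least power of two allowed there, and put
\[
W=5^{2e},\qquad W'=13^e.
\]
By Proposition~\ref{prop:narrow} and the Chinese remainder theorem, we can choose $\delta$ as in that proposition such that $\gamma=16\delta$ satisfies
\begin{equation}\label{eq:par}
n+\gamma=8W^2L,\qquad n-\gamma=W'L'
\end{equation}
with even integers $L$ and $L'$. Since $e=O((\log n)^{1/3})$, the numbers $W,W',\gamma$ are $n^{o(1)}$, whereas $L$ and $L'$ are $n^{1-o(1)}$. For a permutation $\pi$, define its {\it band} by
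\[
B(\pi)=\sum_{-\gamma/2<j\le\gamma/2}\pi^j.
\]
The goal of the section is the following.

\begin{proposition}\label{prop:band}
Let $\pi$ be a permutation of $n+\gamma$ points with $W'$ cycles of length $L'$ and one cycle of length $2\gamma$. Then $J-B(\pi)$ is signable.
\end{proposition}

We begin with patterns that are invariant under a group. Define the sets of integers
\[
\I_0=(-L/2,L/2],\qquad \I_m=(-m\delta,-(m-1)\delta]\cup((m-1)\delta,m\delta]\quad(m\ge1).
\]
Each is invariant under $j\mapsto1-j$, and $\I_1\cup\cdots\cup\I_8=(-\gamma/2,\gamma/2]$. We write $x^{\I}=\{x^j:j\in\I\}$.

\begin{lemma}\label{lem:inv}
Let $\Gamma$ be an abelian group generated by an element $x$ and an elementary abelian subgroup $\Theta$ of order $32$ and index $L$. Let $F=x^{\I_0}\Theta_0$ with $\Theta_0\subseteq\Theta$. Let $H\subseteq F$ and $T\subseteq\Gamma\setminus F$ be unions of sets $x^{\I_m}\theta$ with $1\le m\le17$ and $\theta\in\Theta$. Then the pattern
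\[
S=F\otimes J_{W^2}+(T-H)\otimes I_{W^2}
\]
is signable.
\end{lemma}
\begin{proof}
Obtain $H'$ from $H$ by replacing each $m$ by $m+17$. Then $H'\subseteq F\setminus H$. Adjoin a direct factor $\langle\tau\rangle$ of order two to $\Gamma$. With $I$ and $J$ of order $W$, put
\begin{align*}
S_1={}&\bigl[F\otimes J-(H+H')\otimes I\bigr]\otimes J\\
&+\bigl[H\tau\otimes(J-I)+H'\tau\otimes J+T\otimes I\bigr]\otimes I.
\end{align*}
The two brackets are disjoint subsets of $G=\Gamma\times\langle\tau\rangle\times\Z_W$. With respect to $z=x$, each is a disjoint union of boundedly many pairs $B,B^\dagger$ of boxes. The first is $kW$-signable for a bounded power of two $k$ by Proposition~\ref{prop:wide}. The boxes of the second have one side $\delta$ and the other side $1$, $W-1$ or $W$. So the second is signable by Proposition~\ref{prop:narrow} and Lemma~\ref{lem:sum}~(3). Hence $S_1$ is signable by Lemma~\ref{lem:sum}~(2).

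Obtain $S_2$ from $S_1$ by multiplying by $\tau$ and interchanging the last two tensor factors. Then $S_2$ is signable and has the same degree as $S_1$. Direct addition gives $S_1+S_2=S(1+\tau)$, which is the pattern $S\otimes J_2$. Now apply Lemma~\ref{lem:weave}.
\end{proof}

The bands in Lemma~\ref{lem:inv} follow cycles of equal length. We will reach the cycle type in Proposition~\ref{prop:band} by cutting and rejoining such cycles. Let $\Sigma=\Z_2^3$, written additively, with basis $s_1,s_2,s_3$.

\begin{lemma}\label{lem:switch}
Let $\pi_0$ be a permutation of a set $\Omega$ with $8W^2$ cycles of length $L$, called {\em sheets}. One can assign a {\em class} in $\Sigma$ to each sheet, and choose involutions $\sigma_i$ of $\Omega$ and disjoint subsets $Z_i\subseteq\Omega$ for $i=1,2,3$, such that the following hold.
\begin{itemize}
\item[(a1)] $\sigma_i$ commutes with $\pi_0$ and adds $s_i$ to the class. The set $Z_i$ is $\sigma_i$-invariant and has one point on each sheet.
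\item[(a2)] Cutting a sheet after its three points of $Z_1\cup Z_2\cup Z_3$ leaves three arcs with at least $\gamma/2$ points each.
\item[(a3)] The permutation $\pi$ which equals $\pi_0\sigma_i$ on $Z_i$ for $i=1,2,3$, and $\pi_0$ elsewhere, has $W'$ cycles of length $L'$ and one cycle of length $2\gamma$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $N=8W^2$ and $h=W'-1$, so that $h$ is even. Choose $\nu\equiv1\pmod4$ with $N/W'+1\le\nu\le N/W'+5$. For $1\le a<h$, let $\ell_a=1$ if $a=1$, $\ell_a=3$ if $a$ is even, and $\ell_a=\nu$ otherwise. Define $\ell_h$ by $\sum_{a=1}^h\ell_a=N/2$. Then $\ell_h\equiv3\pmod4$. Since $W\ge W'$, we have $h(\nu+3)\le N$, and hence $\ell_h\ge\nu$.

Name the sheets $(a,j,\pm)$ with $a\in\Z_h$. Here $j$ runs through $\ell_a$ consecutive integers, starting at $0$ for odd $a$ and at $1$ for even $a$. We call $(a,j,+)$ and $(a,j,-)$ {\it opposite}. The {\it $a$th ring} is the cyclic list of the sheets $(a,j,+)$ followed by the sheets $(a+1,j,-)$, both in increasing order of $j$. At every step around a ring, $j$ increases by one modulo $4$. Give a sheet of the $a$th ring the class
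\[
as_3,\quad as_3+s_1,\quad as_3+s_1+s_2\quad\mbox{or}\quad as_3+s_2
\]
according as $j\equiv0,1,2$ or $3\pmod4$. The classes of neighbors in a ring then differ alternately by $s_1$ and $s_2$, and those of opposite sheets differ by $s_3$. This defines three perfect matchings of the sheets.

Divide each sheet $S$ into consecutive arcs $\alpha(S),\beta(S),\omega(S)$, with lengths to be chosen below. Let $\bar S$ be the opposite sheet and $S'$ the next sheet in the ring. Pair the last point of $\alpha(S)$ with that of $\alpha(\bar S)$, and the last point of $\beta(S)$ with that of $\omega(S')$. Let $Z_i$ consist of the points paired along the $i$th matching. This pairing extends uniquely to an involution $\sigma_i$ commuting with $\pi_0$, and (a1) holds. Under $\pi$ the arcs follow one another according to
\[
\alpha(S)\to\beta(\bar S),\qquad\beta(S)\to\alpha(S'),\qquad\omega(S')\to\omega(S).
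\]

Thus the $\omega$-arcs of each ring form one cycle. For fixed $a$, the $\alpha$- and $\beta$-arcs of the sheets $(a,j,\pm)$ form two paths, each containing one arc of every such sheet. Since $\ell_a$ is odd, one path leads from ring $a-1$ to ring $a$, and the other leads from ring $a$ to ring $a-1$. The paths of the first kind join into a single cycle, and so do those of the second kind. So $\pi$ has exactly two further cycles, each containing one arc of every sheet.

It remains to choose the lengths. The first ring has four sheets, and we give its $\omega$-arcs length $\gamma/2$. Every other ring has between $\nu$ and $N$ sheets. By \eqref{eq:par} we have $\nu L\ge L'+L$, so $N\gamma\le L'\le\nu(L-2\gamma)$ for large $n$. We can therefore give the $\omega$-arcs of such a ring lengths in $[\gamma,L-2\gamma]$ with sum $L'$. At least $2\gamma$ points are left on each sheet, and the total number left is
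\[
NL-2\gamma-(W'-2)L'=2L'.
\]
Divide what is left on each sheet into two arcs whose lengths differ by at most one. An even number of sheets have an odd number of points left, so this can be done in such a way that the last two cycles both have length $L'$. Then (a2) and (a3) hold.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:band}]
We may take $\pi$ as in Lemma~\ref{lem:switch}. For $i=1,2,3$, let $\pi_i$ equal $\pi_0\sigma_i$ on $Z_i$ and $\pi_0$ elsewhere. By (a1), each class contains $W^2$ sheets. For each $i$ separately, we can identify $\Omega$ with $\Z_L\times\Sigma\times\Z_W^2$ in such a way that the second coordinate is the class, $\pi_0$ adds $1$ to the first coordinate, $\sigma_i$ adds $s_i$ to the second, and $Z_i$ consists of the points with first coordinate $0$. We call these the {\it $i$th coordinates}. In them, both $\langle\pi_0,\Sigma\rangle$ and $\langle\pi_i,\Sigma\rangle$ are abelian groups which act regularly on $\Z_L\times\Sigma$ and trivially on $\Z_W^2$.

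To have four indices, put $s_4=s_1+s_2+s_3$ and $\pi_4=\pi_0$. Take the fourth coordinates equal to the first, and let $\sigma_4$ add $s_4$.

Write $C=B(\pi_0)$ and $C_i=B(\pi_i)$. By (a2), a path of at most $\gamma/2$ steps along $\pi$, $\pi_0$ or $\pi_i$ crosses at most one cut. Let $|j|\le\gamma/2$. If the $\pi_0$-path from a point $p$ to $\pi_0^j(p)$ crosses no cut, then all of $\pi^j,\pi_1^j,\ldots,\pi_4^j$ agree with $\pi_0^j$ at $p$. If it crosses the cut after a point of $Z_i$, then $\pi^j(p)=\pi_i^j(p)$, and the others agree with $\pi_0^j$ at $p$. Therefore
\begin{equation}\label{eq:lin}
B(\pi)=C+\sum_{i=1}^4(C_i-C).
\end{equation}
Moreover, $\pi_i$ and $\pi_0$ induce the same permutation of the orbits of $\sigma_i$. Hence
\begin{equation}\label{eq:swap}
\pi_i^j(I+\sigma_i)=\pi_0^j(I+\sigma_i)\quad\mbox{for all }j.
\end{equation}

For $s\in\Sigma$, let $K_s$ be the pattern of all pairs of points whose classes differ by $s$. Let $t_1,t_2,t_3$ be the elements of $\Sigma\setminus\{0,s_1,\ldots,s_4\}$. Let $\Lambda=\{\lambda_1,\ldots,\lambda_4\}$ be a Klein four-group, with nonidentity elements $\mu_1,\mu_2,\mu_3$. For $1\le i\le4$ and $1\le l\le3$, define
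\begin{align*}
X_{il}&=\sum_{m=3l+6}^{3l+8}\ \sum_{j\in\I_m}\pi_0^j(I+\sigma_i),\\
P_{i0}&=\Bigl(K_0+K_{s_i}-C_i-\sum_{l=1}^3X_{il}\Bigr)\otimes\lambda_i+C_i\sigma_i\otimes(\Lambda-\lambda_i),\\
P_{il}&=(K_{s_i}-C\sigma_i)\otimes\lambda_i\mu_l+(K_{t_l}+X_{il})\otimes\lambda_i.
\end{align*}
In the $i$th coordinates, Lemma~\ref{lem:inv} applies to these patterns with $\Theta=\Sigma\times\Lambda$. For $P_{il}$ with $l\ge1$, take $x=\pi_0$ and $\Theta_0=\{(s_i,\lambda_i\mu_l),(t_l,\lambda_i)\}$. For $P_{i0}$, take $x=\pi_i$ and $\Theta_0=\{(0,\lambda_i),(s_i,\lambda_i)\}$, and use \eqref{eq:swap} to express $K_0+K_{s_i}$ and $X_{il}$ in terms of $\pi_i$. So all sixteen patterns are signable. Since $X_{il}$ has degree $3\gamma/4$, each of them has degree $2W^2L-\gamma/4$.

We now add them. In $\sum_{l=0}^3P_{il}$, the coefficient of $\lambda_i$ is
\[
K_0+K_{t_1}+K_{t_2}+K_{t_3}+K_{s_i}-C_i.
\]
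The coefficient of each other element of $\Lambda$ is $K_{s_i}-C\sigma_i+C_i\sigma_i$, which equals $K_{s_i}+C-C_i$ by \eqref{eq:swap}. Summing over $i$ and using \eqref{eq:lin}, we get
\[
\sum_{i=1}^4\sum_{l=0}^3P_{il}=\Bigl(J-C-\sum_{i=1}^4(C_i-C)\Bigr)\otimes J_4=(J-B(\pi))\otimes J_4.
\]
Lemma~\ref{lem:weave} with $m=16$ finishes the proof.
\end{proof}

\section{Difference families of type $H_4^\ast$ in $\F_{q^2}\times\Z_3$}\label{sec:DF}

This section is independent of the previous ones. As in \cite{XXSW,LMX}, we combine lines of $\F_{q^2}$ with cyclotomic classes of order eight.

\begin{proposition}\label{prop:DF}
For every prime power $q\equiv3\pmod8$, there is a difference family of type $H_4^\ast$ in $(\F_{q^2},+)\times\Z_3$.
\end{proposition}
\begin{proof}
Let $\omega$ be a primitive element of $\F_{q^2}$, and put $C_j=\omega^j\langle\omega^8\rangle$ and $X_j=C_j-C_{j+4}$. Note that $C_{j+4}$ consists of the negatives of the elements of $C_j$. The set $C_j\cup C_{j+4}\cup\{0\}$ is a union of $(q+1)/4$ one-dimensional $\F_q$-subspaces, which is an odd number. For $j\in\Z_4$, let $Y_j$ be a signed sum of these subspaces in the group ring, with the signs adding up to $1$. Put
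\begin{align*}
U_0&=Y_1+Y_2-Y_3,& U_1&=Y_2+Y_3-Y_0,\\
U_2&=Y_1+Y_3-Y_0,& U_3&=Y_0+Y_2-Y_1.
\end{align*}
Let $g$ generate $\Z_3$, and let $1$ be the identity of the group ring. For $i=0,1,2,3$, define
\[
f_i=X_i(1+g+g^2)+X_{i+2}+Y_{i+1}-Y_{i+3}+1+U_i(g-g^2).
\]
All coefficients of $f_i$ are $\pm1$. Let $B_i$ be the set of elements with coefficient $-1$. It suffices to show that $\sum_i|\psi\phi(f_i)|^2=12q^2+4$ for all characters $\psi$ of $\F_{q^2}$ and $\phi$ of $\Z_3$, not both trivial. If $\psi$ is trivial, then $\psi\phi(f_i)=1\pm q\sqrt{-3}$, as required.

Otherwise, $\psi(z)=\chi(\epsilon(y^qz-yz^q))$ for some $y\ne0$. Here $\chi$ is a fixed nontrivial additive character of $\F_q$, and $\epsilon^q=-\epsilon\ne0$. Let $y\in C_c$. The only one-dimensional subspace on which $\psi$ is trivial is $y\F_q$. So $\psi(Y_j)=\pm q$ if $j\equiv c\pmod4$, and $\psi(Y_j)=0$ otherwise.

Write $\psi(X_{j+c})=\sqrt{-1}\,\xi_j$. Then $\xi_j$ is real and $\xi_{j+4}=-\xi_j$. Substituting $z=yw$, and then replacing $w$ by $w^q$, we find $\xi_{3j}=-\xi_j$. Hence $\xi_0=0$ and $\xi_3=-\xi_1$. For a primitive eighth root of unity $\zeta$, the Gauss sum $\sum_{j=0}^3\zeta^j\psi(X_{j+c})$ has absolute value $q$. This gives $\sum_{j=0}^3\xi_j^2=2\xi_1^2+\xi_2^2=q^2$. The relations among the $\xi_j$ also give, for each value of $c$,
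\[
\sum_{i=0}^3\xi_{i-c}\,\xi_{i+2-c}=0,\qquad\sum_{i=0}^3\xi_{i+2-c}\,\psi(U_i)=0.
\]

The real parts of the four numbers $\psi\phi(f_i)$ are $1,1,1+q,1-q$ in some order, and they contribute $2q^2+4$. The imaginary parts are $3\xi_{i-c}+\xi_{i+2-c}$ if $\phi$ is trivial, and $\xi_{i+2-c}\pm\sqrt3\,\psi(U_i)$, with a sign independent of $i$, if it is not. In both cases they contribute $10q^2$.
\end{proof}

Theorem~\ref{thm:three} follows by applying the Wallis--Whiteman array.

\section{Conclusion}

We can now prove Theorem~\ref{thm:main}. First let $n$ be a sufficiently large multiple of $16$, and keep the notation of Section~\ref{sec:band}.

Let $G=\langle x\rangle\times\langle\tau\rangle$, where $x$ has order $L'$ and $\tau$ has order $2$. The disjoint subsets
\[
D=\langle x\rangle\tau,\qquad E=\{x^j:-\gamma/2<j\le\gamma/2\}
\]
are symmetric with respect to $x$. By Proposition~\ref{prop:wide}, $D$ is $kW'$-signable for a bounded power of two $k$. By Proposition~\ref{prop:narrow} and Lemma~\ref{lem:sum}~(3), $E$ is signable. So Lemma~\ref{lem:sum}~(2) shows that
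\[
S_0=D\otimes J_{W'}+E\otimes I_{W'}=\begin{pmatrix}\Delta&J\\J&\Delta\end{pmatrix}
\]
is signable. Here $\Delta$ is the band of a permutation of $n-\gamma$ points with $W'$ cycles of length $L'$.

Let $\Delta'$ be the band of a single cycle of length $2\gamma$. Shifting its columns cyclically by $\gamma$ gives $J-\Delta'$. Hence, by Proposition~\ref{prop:band}, both
\[
S_1=\begin{pmatrix}J-\Delta&J\\J&J-\Delta'\end{pmatrix}\quad\mbox{and}\quad S_2=\begin{pmatrix}J-\Delta&J\\J&\Delta'\end{pmatrix}
\]
are signable. The patterns $S_0,S_1,S_2$ all have degree $n$.

Take disjoint sets $A_1,A_2,A_3$ of sizes $n-\gamma$, $n-\gamma$ and $2\gamma$. Place $S_0$ on $A_1\cup A_2$, $S_1$ on $A_1\cup A_3$, and $S_2$ on $A_2\cup A_3$. Their sum is $J_{2n}$, and every point is used twice. By Lemma~\ref{lem:weave}, $J_{2n}$ is signable. That is, there is a Hadamard matrix of order $2kn$ for a bounded power of two $k$.

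For an arbitrary large $n$, apply this to $16n$. Each of the finitely many remaining values of $n$ has a Hadamard matrix of order $2^sn$ for some $s$, by \cite{S76}. Since the order of a Hadamard matrix can always be doubled, one exponent $t$ works for all $n$. This proves Theorem~\ref{thm:main}. \qed

\begin{remark}
The constant $t$ is large mainly because each use of Lemma~\ref{lem:sum} squares $k$, and the number of uses depends on the number of summands in Theorem~\ref{thm:waring}. The last step alone costs a factor $4$, so this construction cannot reach the conjectured value $t=2$.
\end{remark}

\end{document}
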